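\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\newcommand{\plog}{\operatorname{polylog} n}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Power of $d$ Choices with Limited Independence:\\ The Heavily Loaded Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $m$ balls arrive one at a time, and let each go to the least loaded of $d$ bins out of $n$, selected by hash functions $h_1,\dots,h_d$. Berenbrink et al.~[STOC'00] proved that with fully random hashing the fullest bin gets at most $\frac mn+\frac{\log\log n}{\log d}+O(1)$ balls whp, however large $m$ is. Many explicit hash functions match this bound when $m=O(n)$, but their analyses do not reach the heavily loaded case $m\gg n$.

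We prove that $\plog$-independent hash functions achieve the same bound for \emph{every} $m$, both whp and in expectation. With V\"ocking's Always-Go-Left algorithm they achieve $\frac mn+\frac{\log\log n}{d\log\varphi_d}+O(1)$, again as in the fully random setting. Thus polynomials of polylogarithmic degree suffice, and so does double tabulation, which is evaluated in constant time.

The proof has two parts of independent interest. First, limited independence fools a circuit of \emph{any depth} if each of its gates is close in $L_4$ to a low-degree polynomial. Second, the $d$-choice process forgets a roughly balanced state within $n\plog$ balls, even if that state was chosen with full knowledge of the balls to come.
\end{abstract}

\section{Introduction}
Consider $m$ balls that are to be distributed, in a given order, among $n$ bins. In the \textbf{$d$-choice paradigm} of Azar et al.~\cite{Azar}, hash functions $h_1,\dots,h_d$ offer each ball $d$ bins, and the ball takes a least loaded one. For $m=O(n)$ and fully random hashing the maximum load is\footnote{We write $\log$ for the binary logarithm. By whp we mean with probability $1-n^{-\gamma}$ for any fixed $\gamma$.} $\frac{\log\log n}{\log d}+O(1)$ whp. V\"ocking~\cite{Voc} improved this to $\frac{\log\log n}{d\log\varphi_d}+O(1)$, where $\varphi_d$ is the positive root of $x^d=x^{d-1}+\dots+1$. His \textbf{Always-Go-Left algorithm} takes one choice from each of $d$ tables and resolves ties in favour of the leftmost table.

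The advantage of choice is greatest in the \textbf{heavily loaded case} $m\gg n$. With one choice, the \textbf{gap} between the maximum load and $m/n$ grows like $\sqrt{(m/n)\log n}$. With two choices it does not grow at all.

\begin{theorem}[Berenbrink, Czumaj, Steger and V\"ocking~\cite{Ber}]\label{berthm}
Fix $d\ge2$ and $\gamma>0$, and let the choices be fully random. For every $m$, with probability $1-n^{-\gamma}$, the gap is at most $\frac{\log\log n}{\log d}+O(1)$ in the scheme of Azar et al., and at most $\frac{\log\log n}{d\log\varphi_d}+O(1)$ with Always-Go-Left.
\end{theorem}

Fully random functions are too large to store, and a long line of work replaces them by explicit ones when $m=O(n)$~\cite{Woelf,Rein,Dahl,Chen,AKT}. Aamand, Knudsen and Thorup~\cite{AKT} did so for simple tabulation and raised the heavily loaded case as an open problem. As far as we know, no explicit hash family of size small compared with the number of bins was known to give the bounds of Theorem~\ref{berthm} for these two schemes. In this paper we show that every family of polylogarithmic independence does.

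\subsection{Limited independence}
A random function $h:[u]\to R$ is \textbf{$k$-independent}~\cite{Weg} if any $k$ distinct keys get independent uniform values. When $|R|$ is a power of two, a random polynomial of degree $k-1$ over a binary field gives such a function, described by $O(k\log(u|R|))$ bits. Siegel~\cite{Sieg} showed that high independence is compatible with constant evaluation time. A simpler construction is Thorup's \textbf{double tabulation}~\cite{Mik}, which applies simple tabulation twice. With $c$ characters it takes time $O(c)$ and space $O(cu^{1/c})$. Once its first set of tables is an expander, which a random set is with probability $1-o(1)$, it is $u^{\Omega(1/c^2)}$-independent.

\subsection{Main results}
The balls are distinct keys in a fixed order, and ties go to the choice with the smallest index. We say that \textbf{the choices are $k$-independent} if $x\mapsto(h_1(x),\dots,h_d(x))$ is $k$-independent. This holds when $h_1,\dots,h_d$ are drawn independently from $k$-independent families.

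\begin{theorem}\label{mainthm}
There is an absolute constant $C$ with the following property. Fix $d\ge2$ and $\gamma>0$, and let $n$ be sufficiently large. Place any number $m$ of balls into one table of $n$ bins using $d$ choices that are $\lceil\log^Cn\rceil$-independent. Then the maximum load is at most
\[
\frac mn+\frac{\log\log n}{\log d}+O(1)
\]
with probability $1-n^{-\gamma}$, and also in expectation. The $O(1)$ term depends only on $d$ and $\gamma$.
\end{theorem}

\begin{theorem}\label{leftthm}
Suppose that in Theorem~\ref{mainthm} we instead use Always-Go-Left with $d$ tables of size $n/d$. Then the maximum load is at most $\frac mn+\frac{\log\log n}{d\log\varphi_d}+O(1)$ with probability $1-n^{-\gamma}$, and also in expectation.
\end{theorem}

Neither the independence nor the gap depends on $m$, and the allocation schemes are unchanged. For $u=n^{O(1)}$, the fully random bounds are therefore attained with $\plog$ random bits, and also in constant time with space $n^\varepsilon$. We have not tried to optimise $C$, and our value is large.

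Simple tabulation is only $3$-independent, so the question of~\cite{AKT} in its literal form is not settled here. For that scheme we prove a polylogarithmic gap when $m=n^{O(1)}$ (Theorem~\ref{tabthm}).

\subsection{Technical contributions}
For $m=O(n)$, a high load has a witness tree of $O(\log n)$ balls, and such a tree cannot tell limited from full independence. In the heavily loaded case no small witness is known. The existing proofs~\cite{Ber,PTW,TW} use that each ball is independent of the current loads, which depend on all earlier balls. With a short seed, the loads may instead determine all future balls. We have three tasks:
\begin{enumerate}
\item[(1)] Show that limited independence fools $n\plog$ steps of the process from a \emph{fixed} state.
\item[(2)] Show that after any number of balls all loads are within $\plog$ of the average.
\item[(3)] Show that after $n\plog$ further balls, \emph{every} such state is dominated, up to one ball per bin, by the process started from a flat state.
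\end{enumerate}

Step (1) does not follow from Braverman's theorem on $\mathrm{AC}^0$~\cite{Brav}, since the natural circuit for the process has unbounded depth. Like Bazzi~\cite{Baz} and Braverman we use polynomial approximation. The new point is that the polynomials at the different gates can check each other. Their local consistency is itself a low-degree statement, so it survives limited independence, and errors do not accumulate with the depth.

Step (3) is a worst-case form of the short memory property of~\cite{Ber}. We follow a whole ordered family of processes at once, as is done with second-class particles in interacting particle systems~\cite{Lig}. Relative to this family the $d$-choice rule acts as a sorting network. Expansion forces the network to nearly sort every input, in the spirit of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}, and step (1) lets us verify the expansion.

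Step (2) adapts the potential function of Peres, Talwar and Wieder~\cite{PTW}, and we postpone it to an appendix.

\subsection{Alternatives}
Witness trees apply for all $m$, but give a gap of $\log\log n+O(m/n)$; see the discussion in~\cite{BK}. The one-choice gap $O(\sqrt{(m/n)\log n})$ can be obtained from a short seed~\cite{Chen}, but it too grows with $m$. Full randomness on $m$ keys can be simulated in constant time~\cite{PP}, at the price of space linear in $m$. The simpler proof of a weaker form of Theorem~\ref{berthm} by Talwar and Wieder~\cite{TW} still needs fresh randomness for every ball.

\subsection{Structure of the paper}
Section~\ref{prel} fixes notation. Section~\ref{foolsec} carries out step (1), and Section~\ref{forgetsec} carries out step (3) apart from one probabilistic lemma. Appendix~\ref{roughapp} contains step (2), and Appendix~\ref{roundapp} proves the missing lemma. Theorems~\ref{mainthm} and~\ref{leftthm} are deduced in Appendix~\ref{finishapp}. Appendix~\ref{openapp} treats simple tabulation and lists open problems.

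\section{Preliminaries}\label{prel}
We treat both schemes together. Let $V=\{1,\dots,n\}$ be the bins. Either $V_1=\dots=V_d=V$, or $V_1,\dots,V_d$ partition $V$ into equal tables. Ball $t$ has choices $\omega_t=(\omega_t(1),\dots,\omega_t(d))$ in $\Omega=V_1\times\dots\times V_d$. We write $\P_*,\E_*$ for fully random choices, and $\P,\E$ for the choices of limited independence. A fully random ball chooses all of $j$ given distinct bins with probability at most $(d/n)^j$.

Throughout, $n$ is sufficiently large. Hidden constants may depend on $d$, but the exponent in $\plog$ does not. A quantity is \textbf{negligible} if it is $n^{-\omega(1)}$, uniformly in $m$.

A \textbf{process} is the sequence of load vectors $y_0,y_1,\dots$ produced from a start $y_0\in\Z^V$. Processes that are compared use the same choices. Adding a constant to the start adds it to the whole process. We write $z_+=\max(z,0)$.

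\begin{lemma}\label{mono}
If a ball goes to $u$ in the process $x$ and to $v\ne u$ in the process $y$, then just before this ball $x(u)-y(u)<x(v)-y(v)$. Consequently $\sum_v(x_t(v)-y_t(v))_+$ never increases, and $x_0\le y_0$ implies $x_t\le y_t$.
\end{lemma}
\begin{proof}
We have $x(u)\le x(v)$ and $y(v)\le y(u)$. Both cannot be equalities, as ties are broken in the same way. The ball thus moves a unit of $x-y$ from a larger coordinate to a smaller one.
\end{proof}

For matrices, $\|\cdot\|$ is the operator norm. We use the matrix Freedman inequality.

\begin{lemma}[Tropp~\cite{Tropp}]\label{freedman}
Let $X_1,X_2,\dots$ be real $n_1\times n_2$ martingale differences with $\|X_t\|\le R$. Suppose that the sums of the conditional expectations of $X_tX_t^\top$, and of $X_t^\top X_t$, always have norm at most $\sigma^2$. Then $\|\sum_tX_t\|\ge\lambda$ has probability at most $(n_1+n_2)\exp(-\lambda^2/(2\sigma^2+2R\lambda/3))$.
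\end{lemma}

The next lemma turns such a bound into a statement about polynomials.

\begin{lemma}\label{trace}
Let $Z$ be a random matrix whose dimensions and entries are bounded by $n^{O(1)}$. Suppose that $\lambda\ge1$ and $\P_*(\|Z\|>\lambda)\le e^{-\log^4n}$. Put $q=\lceil\log^2n\rceil$ and $Q=\operatorname{tr}((ZZ^\top)^q)/(2\lambda)^{2q}$. Then $Q\ge0$, we have $Q\ge1$ whenever $\|Z\|\ge2\lambda$, and $\E_*Q^4$ is negligible.
\end{lemma}
\begin{proof}
The first two claims are clear, and $\E_*Q^4\le n^{O(1)}4^{-4q}+n^{O(q)}e^{-\log^4n}$.
\end{proof}

\section{Fooling deep circuits}\label{foolsec}
An \textbf{observable} is either the tuple $\omega_t$, or a load $y_t(v)$ in a process with a fixed start. Different observables may belong to different processes. The following theorem is step (1).

\begin{theorem}\label{transfer}
For every $A\ge1$ there is a $C$ such that the following holds for $M\le n\log^An$ balls. If the choices are $\lceil\log^Cn\rceil$-independent, then the joint distribution of any $\ell\le\log^An$ observables is within total variation distance $n^{-\log^An}$ of their distribution under fully random choices.
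\end{theorem}

We first prove a general result that contains the main idea. In it, $\Omega$ may be any finite set. A function on $\Omega^M$ has \textbf{degree} at most $k$ if it is a sum of functions that each depend on at most $k$ coordinates. The norms $\|\cdot\|_2$ and $\|\cdot\|_4$ refer to the uniform distribution.

\begin{definition}
A \textbf{circuit} on $\Omega^M$ is a sequence of Boolean gates. Each gate is a constant, the NAND of two earlier gates, or a \textbf{selector}. A selector has an index $t$ and an earlier gate $g_o$ for every $o\in\Omega$, and it outputs $g_{\omega_t}$. The \textbf{size} is the number of gates and wires.
\end{definition}

\begin{theorem}\label{circuit}
Consider a circuit of size $N$. Suppose that for every gate $g$ there is a real function $p_g$ of degree at most $k\ge1$ with $\|g-p_g\|_4\le\varepsilon\le1$. If the coordinates of $\omega$ are $4k$-independent, then $|\E g-\E_*g|=O(\varepsilon\sqrt N)$ for every gate $g$.
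\end{theorem}
\begin{proof}
Take $p_g=g$ for the constants. Consider the following \emph{checks}:
\begin{itemize}
\item $p_g(1-p_g)$, for every gate $g$;
\item $p_g-1+p_ap_b$, for every gate $g=\mathrm{NAND}(a,b)$;
\item $\mathbf 1[\omega_t=o]\,(p_g-p_{g_o})$, for every selector $g$ with index $t$ and every $o\in\Omega$.
\end{itemize}
Each check vanishes if the polynomials are replaced by their gates. By Cauchy--Schwarz, $\|p_ap_b-ab\|_2\le3\varepsilon$, so each check has $L_2$ norm at most $4\varepsilon$. The square of a check has degree at most $4k$, and hence the same expectation under $\E$ as under $\E_*$. Let $B$ be the event that some check exceeds $1/100$ in absolute value. Markov's inequality gives $\P(B)=O(N\varepsilon^2)$.

Outside $B$, each $p_g$ is within $2|p_g(1-p_g)|\le1/50$ of $0$ or $1$. The other checks show, by induction along the circuit, that this nearby value is $g$. Therefore
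\[
\E|g-p_g|\le2\,\E|p_g(1-p_g)|+\sqrt{\E(1+|p_g|)^2\cdot\P(B)}=O(\varepsilon\sqrt N).
\]
Finally, $\E p_g=\E_*p_g$ and $|\E_*p_g-\E_*g|\le\varepsilon$.
\end{proof}

To find the polynomials we use noise. Let $\E_t$ average a function over coordinate $t$. For complex $z$ put
\[
T_z=\prod_{t=1}^M\big(\E_t+z(I-\E_t)\big).
\]
Then $T_zg=\sum_jz^jg_j$, where $g_j$ has degree at most $j$. For $0<\tau<1$, the operator $T_{1-\tau}$ averages over resampling each coordinate independently with probability $\tau$. The next lemma rests on a dual form of the heat smoothing estimates of Mendel and Naor~\cite{MN} and of Eskenazis and Ivanisvili~\cite{EI}. We give a direct proof that works for any $\Omega$.

\begin{lemma}\label{smooth}
Let $f:\Omega^M\to[0,1]$, let $0<\tau<1$, and let $r\ge1$ be an integer. There is a real function $p$ of degree $O(\tau^{-8}(r+\log(1/\tau)))$ with $\|f-p\|_4\le\|(I-T_{1-\tau})^rf\|_4+2^{-r}$.
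\end{lemma}
\begin{proof}
We first show that $T_z$ is a contraction on complex $L_4$ for all $z$ in the convex hull $K$ of the point $1$ and the disc $|z|\le1/3$. By Fubini it suffices to treat one coordinate. The operator is then affine in $z$, so we may assume $|z|\le1/3$.

Write a function as $a+g$, with $a$ constant and $g$ of mean zero, and put $\xi=2\operatorname{Re}(\bar ag)+|g|^2$. Then
\[
\|a+g\|_4^4=|a|^4+B(g),\qquad\text{where } B(g)=2|a|^2\|g\|_2^2+\|\xi\|_2^2 .
\]
From $|g|^4\le2\xi^2+8|a|^2|g|^2$ we get $\|g\|_4^4\le4B(g)$. Hence
\[
B(zg)\le10|z|^2|a|^2\|g\|_2^2+2|z|^4\|g\|_4^4\le(5|z|^2+8|z|^4)B(g)\le B(g),
\]
which is the contraction property.

By the binomial theorem, $f-(I-T_{1-\tau})^rf=T_{1-\tau}g$ for a real function $g$ with $|g|\le2^r$. Let $\psi(w)=1-(1-w)^{1/8}$. It maps the open unit disc into a sector with apex $1$, radius $2^{1/8}$ and half-angle $\pi/16$. This sector lies in the triangle with corners $1$ and $-\frac15\pm\frac i4$, and so in $K$.

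Thus $F(w)=T_{\psi(w)}g=\sum_jF_jw^j$ is analytic in the disc with $\|F(w)\|_4\le2^r$. Cauchy's estimate gives $\|F_j\|_4\le2^r$. The function $F_j$ is real, and it has degree at most $j$ because $\psi(0)=0$. Since $\psi(1-\tau^8)=1-\tau$, the function $p=\sum_{j\le k}F_j\,(1-\tau^8)^j$ satisfies
\[
\|T_{1-\tau}g-p\|_4\le2^r\tau^{-8}e^{-k\tau^8}.
\]
Taking $k=\lceil\tau^{-8}(2r+8\ln(1/\tau))\rceil$ completes the proof.
\end{proof}

\subsection{Proving Theorem~\ref{transfer}}
It remains to show that loads are stable under noise. The reason is that changing a ball creates only a bounded number of discrepancies. These move around but never multiply, and under full randomness they rarely meet.

\begin{lemma}\label{stable}
Let $M\le Rn$ with $R\ge1$, and let $f:\Omega^M\to[0,1]$ be a function of $\ell\ge1$ observables. Let $r\ge\ell\log n$ be an integer, and assume $r,R\le\plog$. Then for $\tau=R^{-2}r^{-12}$ we have $\|(I-T_{1-\tau})^rf\|_4\le2^{-r}$.
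\end{lemma}
\begin{proof}
Give each ball $r+1$ independent uniform \emph{versions} of its choices, numbered $0,\dots,r$. Let $B_t$ be the set of bins occurring among the $D=(r+1)d$ entries of ball $t$. Independently, give each ball each of the \emph{marks} $1,\dots,r$ with probability $\tau$.

For $J\subseteq\{1,\dots,r\}$, let $\omega^J$ use for each ball the version given by its largest mark in $J$, and version $0$ if there is none. Then $(I-T_{1-\tau})^rf(\omega^\emptyset)$ is the conditional expectation, given $\omega^\emptyset$, of
\[
\Sigma=\sum_J(-1)^{|J|}f(\omega^J).
\]
As $|\Sigma|\le2^r$, it suffices by Jensen's inequality to show that $\Sigma\ne0$ has probability at most $2^{-8r}$.

\paragraph*{Tokens.} For each of the at most $\ell$ starts involved, define two load sequences $y^-$ and $y^+$. Both treat unmarked balls as usual. At a marked ball $t$, the sequence $y^-$ does nothing, while $y^+$ adds one to every bin of $B_t$. By Lemma~\ref{mono}, the process $y^J$ driven by $\omega^J$ satisfies $y^-\le y^J\le y^+$ for every $J$.

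Think of $y^+(v)-y^-(v)$ as a number of \emph{tokens} in bin $v$. Over all starts, a marked ball creates at most $\ell D$ tokens, and we say that it \emph{owns} them. By Lemma~\ref{mono}, an unmarked ball $t$ can only move existing tokens within $B_t$. We use a fixed rule to decide which token moves. Ball $t$ \emph{touches} all tokens in $B_t$, including any it creates. Form a graph on the marked balls by joining two of them if some ball touches a token of each.

If bin $v$ holds no token at time $t$, then $y_t^J(v)$ does not depend on $J$. If it holds a token, then $y_t^J(v)$ depends on $J$ only through the marks occurring in the component of the token's owner. This follows by induction on $t$. Indeed, the new loads in $B_t$ are determined by the old loads in $B_t$ and the version of ball $t$. The owners of all tokens in $B_t$ lie in one component, which contains $t$ if $t$ is marked.

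Hence $f(\omega^J)$ depends on $J$ only through the marks in at most $\ell$ components. If some mark is missing from these components, the terms of $\Sigma$ cancel in pairs. Otherwise, start with one ball from each component and add neighbours one at a time. We obtain a set $W$ of $z\le r$ marked balls that carry at least $r$ marks in total and induce a subgraph with at most $\ell$ components.

\paragraph*{Counting.} Fix $W$. It carries at least $r$ marks with probability at most $\binom{zr}{r}\tau^r\le(er\tau)^r$. Condition on the marks and reveal the balls in order, keeping track of the graph induced on $W$. Tokens in the same bin have been touched together, so their owners are already joined.

Let $X_t$ count the entries of ball $t$ that fall in bins already holding a token of $W$. There are at most $r\ell D$ such bins. So given the past, $X_t\ge j$ has probability at most $\rho^j$, where $\rho=r^5/n\ge Dd\cdot r\ell D/n$. Ball $t$ lowers the number of components by at most $X_t$ if $t\in W$, and by at most $(X_t-1)_+$ otherwise.

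Put $\lambda=n/(2Rr^{10})$, so that $1\le\lambda\le n$ and $\lambda\rho\le1/2$. The conditional means of $\lambda^{X_t}$ and $\lambda^{(X_t-1)_+}$ are at most $1+2\lambda\rho$ and $1+2\lambda\rho^2$. If $X$ is the total decrease in the number of components, the mean of $\lambda^X$ is therefore at most $\exp(2\lambda\rho r+2\lambda\rho^2M)\le e^2$. Thus $X\ge z-\ell$ has probability at most $e^2\lambda^{\ell-z}$.

Summing over $W$, and using $\lambda^\ell\le2^r$ and $M/\lambda\le2R^2r^{10}$, we find that $\Sigma\ne0$ has probability at most
\[
\sum_{z\le r}M^z(er\tau)^re^2\lambda^{\ell-z}\le e^2r\,(4e/r)^r\le2^{-8r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Given $\omega_t=o$, the bit $\mathbf 1[y_t(v)\ge h]$ is determined by the bits $\mathbf 1[y_{t-1}(u)\ge h']$, where $h'\in\{h-1,h\}$ and $u$ is $v$ or a bin of $o$. It is therefore computed by a selector whose inputs are formulas of constant size. Only $M$ values of $h$ give a non-constant bit. The bits $\mathbf 1[\omega_t=o]$ are selectors on constants.

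So the event that our observables take prescribed values is computed by a circuit of size $n^{O(1)}$ in which every gate is a function of at most $\log^An$ observables. Apply Lemmas~\ref{stable} and~\ref{smooth} with $r=\lceil\log^{A+2}n\rceil$. Every gate is within $2^{1-r}$ in $L_4$ of a function of degree $\plog$. By Theorem~\ref{circuit}, the probability of the event changes by at most $n^{O(1)}2^{-r}$. It remains to sum over the $n^{O(\ell)}$ possible values.
\end{proof}

A \textbf{local statistic} is a sum of $n^{O(1)}$ terms, each a $[-1,1]$-valued function of $O(1)$ observables. Expanding products and applying Theorem~\ref{transfer} with $A\ge9$ gives the form we need later.

\begin{corollary}\label{local}
Let $M\le n\plog$, and let the independence be a sufficiently large power of $\log n$. For any product of at most $\log^8n$ local statistics, the expectations under $\E$ and $\E_*$ differ by at most $n^{-\log^8n}$.
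\end{corollary}

\section{Forgetting the past}\label{forgetsec}
Put $G=\lceil\log^9n\rceil$. The following theorem is step (3).

\begin{theorem}\label{forget}
There is an $M_0\le n\plog$ such that the following holds, except with negligible probability, if the independence is a sufficiently large power of $\log n$. Let $y$ be the process started from zero. Then \emph{simultaneously for all} starts $x_0$ with $\sum_vx_0(v)=0$ and $\max_v|x_0(v)|\le G$, we have $x_{M_0}\le y_{M_0}+1$.
\end{theorem}

For $a\in\Z$, let $y^a$ be the process with start $y^a_0(v)=\lfloor(a+v-1)/n\rfloor$. This start has total load $a$. We have $y^0=y$, $y^{a-1}\le y^a$ and $y^{a+n}=y^a+1$. At any time, $y^a$ and $y^{a-1}$ therefore differ by exactly one ball.

\begin{definition}
We call this ball \textbf{slot} $a$. Its \textbf{bin} $\pi(a)$ is the bin where $y^a$ and $y^{a-1}$ differ, and its \textbf{height} is $H(a)=y^a(\pi(a))$. A ball \textbf{touches} a slot if the bin of the slot is among its choices. Given another process $x$, slot $a$ is \textbf{filled} if $x(\pi(a))\ge H(a)$, and \textbf{empty} otherwise.
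\end{definition}

Any $n$ consecutive slots lie in distinct bins. Slot $a+n$ lies in the same bin as slot $a$, one level higher. A ball can change the bin, height or status only of the slots that it touches. The number of filled slots greater than $c$ is
\[
E_c=\sum_v(x(v)-y^c(v))_+,
\]
and this never increases by Lemma~\ref{mono}. We must show that $E_n$ reaches zero.

For $x$ as in the theorem, the slots $a\le-Gn$ are always filled and the slots $a>Gn$ are always empty. Since $x$ and $y^0$ have the same total load, $E_0$ also equals the number of empty slots $a\le0$.

\begin{definition}
Let $a'<a<a'+n$. A ball \textbf{compares} $a$ with $a'$ if, when it arrives, the two slots have the same height $H$, it touches both, and each of its bins other than $\pi(a)$ has load at least $H$ in $y^{a'}$.
\end{definition}

This definition does not refer to $x$. The next lemma shows that a comparison acts like a comparator in a sorting network.

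\begin{lemma}\label{compare}
If a ball compares a filled slot $a$ with an empty slot $a'$, then it decreases $E_c$ for every $c$ with $a'\le c<a$.
\end{lemma}
\begin{proof}
In $y^c$ the bin $u=\pi(a)$ has load $H-1$ and the other chosen bins have load at least $H$. So $y^c$ puts the ball in $u$, where $x(u)\ge H>y^c(u)$. Since $x(\pi(a'))<H$, the process $x$ puts it in a bin $v\ne u$ with $x(v)<H\le y^c(v)$.
\end{proof}

We fix the parameters
\[
L=\lceil\log^2n\rceil,\quad\beta=\frac1{100G\log n},\quad\theta=\frac\beta{8L^2},\quad\Delta=\lceil\log^{70}n\rceil,\quad b=\Big\lfloor\frac n{\log^{80}n}\Big\rfloor,
\]
and let $s$ be the largest multiple of $b$ that is at most $n/(3\log n)$. Then $s\ge n/(4\log n)$.

The slots are divided into \textbf{segments}, segment $j$ being $(js,(j+1)s]$, and more finely into \textbf{blocks} $(ib,(i+1)b]$. The multiples of $b$ are called \textbf{boundaries}. Only segments and boundaries inside $[-2Gn,2Gn]$ will be considered. Time is divided into \textbf{rounds}, each consisting of $4L$ \textbf{pieces} of $\Delta n$ balls.

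A ball that touches two or more slots of one block is a \textbf{link} between them. The links of a round divide every block into connected \textbf{components}. A link may exchange the status of its slots without decreasing $E_c$ at any boundary, so we need links to be sparse.

\begin{definition}
A round is \textbf{good} if the following two conditions hold.
\begin{itemize}
\item \textbf{G1:} Every component has at most $L$ slots and at most $L$ links.
\item \textbf{G2:} Let $S$ be a subset of a segment $j$ and $S'$ a subset of segment $j-1$, with $|S'|\ge\theta s$ and $s-|S'|\le|S|/\theta$. Then in each piece, at least $|S|/\theta$ balls compare a slot of $S$ with a slot of $S'$.
\end{itemize}
\end{definition}

\begin{lemma}\label{goodround}
Consider $\plog$ rounds. If the independence is a sufficiently large power of $\log n$, then all of them are good except with negligible probability.
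\end{lemma}

This is proved in Appendix~\ref{roundapp}. The rest of the argument is deterministic, which is why it covers all starts $x_0$ at once.

\begin{lemma}\label{progress}
Suppose that at the start of a good round, segment $j$ has $N\ge1$ filled slots, while segment $j-1$ has at least $\beta s$ empty slots and at most $N/\beta$ filled slots. Then during the round, the sum of $E_c$ over the boundaries $c\in[(j-1)s,(j+1)s]$ decreases by at least $\beta N/(4L)$.
\end{lemma}
\begin{proof}
Suppose that the decrease is $\delta<\beta N/(4L)$. The number of filled slots in the block $(c,c+b]$ is $E_c-E_{c+b}$. Over all blocks of the two segments, these numbers therefore change at most $2\delta$ times.

Call a component \emph{steady} if its number of filled slots is constant during the round. A ball touches at most one component of each block, so at most $2\delta$ components in the two segments are not steady. By G1, segment $j$ has at least $N/L-2\delta\ge N/(2L)$ steady components containing a filled slot. Likewise, as $N\le s$, segment $j-1$ has at least $\beta s/(2L)$ steady components containing an empty slot.

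Each component has links in at most a quarter of the pieces. By averaging, there is one piece in which at least half of the components of each of these two families have no link. During this piece a ball touches at most one slot of such a component. Since the component is steady, none of its slots changes status.

Let $S$ be the slots of segment $j$ that are filled throughout the piece, and $S'$ the slots of segment $j-1$ that are empty throughout it. Then $|S|\ge N/(4L)$ and $|S'|\ge\beta s/(4L)\ge\theta s$. Any other slot of segment $j-1$ lies in a component that is not steady or that had a filled slot at the start of the round. Hence
\[
s-|S'|\le L(N/\beta+2\delta)\le2LN/\beta\le|S|/\theta.
\]
By G2 and Lemma~\ref{compare}, $E_{js}$ decreases by at least $|S|/\theta\ge N>\delta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forget}]
By Lemma~\ref{goodround}, it suffices to show that $E_n=0$ after $\plog$ good rounds, where this number of rounds depends only on $n$. Let $B\le\plog$ be the number of boundaries.

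\paragraph*{Stage 1: Sorting most slots.} An \emph{inversion} is a segment with at least $\beta s$ filled slots lying directly above a segment with at least $\beta s$ empty slots. If a round starts with an inversion, then by Lemma~\ref{progress} the sum of $E_c$ over all boundaries decreases by at least $\beta^2s/(4L)$. This sum is at most $3GnB$. So within $\plog$ rounds we reach a time with no inversion.

At this time, let $j$ be the lowest segment with at least $\beta s$ empty slots. By induction, every higher segment has fewer than $\beta s$ filled slots. The segments meeting $(-Gn,Gn]$ have total length at most $3Gn$, and $3\beta Gn\le s/4$. Hence at most $s/4$ slots below segment $j$ are empty, and at most $s/4$ slots above it are filled.

If $j\ge1$, then segment $0$ gives $E_0\ge(1-\beta)s$, while at most $s/4$ of the slots $a\le0$ are empty. This is impossible, as these two counts are equal. So $j\le0$, and from now on $E_s\le s/4$.

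\paragraph*{Stage 2: Removing the rest.} Let $\Phi=\sum_{c\ge s}2^{c/s}E_c$, summed over boundaries, and write $e_j=E_{js}$. At the start of a round, choose the least $j\ge1$ that maximises $2^je_j$.

If $j=1$, then $e_i\le2^{1-i}s/4<1$ for $i=\lceil\log n\rceil$. Since $is\le n$, we get $E_n=0$ and are done.

If $j\ge2$, then segment $j$ has $N=e_j-e_{j+1}\ge e_j/2>0$ filled slots. Segment $j-1$ has at most $e_{j-1}\le2e_j\le4N$ filled slots, and also at most $e_1\le s/4$. Lemma~\ref{progress} shows that $\Phi$ decreases by at least $2^{j-1}\beta e_j/(8L)$. On the other hand, $1\le\Phi\le B2^{j+1}e_j$ at the start of the round. So $\Phi$ shrinks by a factor $1-\beta/(32LB)$. Initially $\log\Phi\le2Gn/s+O(\log n)\le\plog$, so this case occurs in at most $\plog$ rounds.
\end{proof}

\subsection*{Summary}
Theorem~\ref{forget} replaces the true process by one that starts from a flat state and sees only the last $n\plog$ balls. Theorem~\ref{transfer} then lets us treat those balls as fully random. It remains to show that the true process is roughly balanced before these balls arrive, and that rounds are good. Both are done in the appendices.

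\appendix
\section{A rough bound for any number of balls}\label{roughapp}
Given a load vector, let $u(v)$ be the load of $v$ minus the average load. For $\alpha>0$ put
\[
\Gamma=\sum_v\cosh(\alpha u(v)),\qquad\sigma(v)=\sinh(\alpha u(v)),\qquad\|\sigma\|_1=\sum_v|\sigma(v)|\ge\Gamma-n.
\]
For $o\in\Omega$, let $\operatorname{sp}(o)=\max_i\sigma(o(i))-\min_i\sigma(o(i))$. Then
\begin{equation}\label{minmean}
\min_i\sigma(o(i))\le\frac1d\sum_i\sigma(o(i))-\frac{\operatorname{sp}(o)}d.
\end{equation}

\begin{lemma}\label{spread}
For uniformly random $o\in\Omega$, the mean of $\operatorname{sp}(o)$ is at least $\|\sigma\|_1/(6n)$.
\end{lemma}
\begin{proof}
Let $u_0$ be a median of $u$, and by symmetry assume $u_0\ge0$. Put $\sigma_0=\sinh(\alpha u_0)$. At most $n/2$ bins have $u(v)<0$, and their values $|u(v)|$ add up to at least $nu_0/2$. By convexity, their values $|\sigma(v)|$ add up to at least $n\sigma_0/2$. Hence $n\sigma_0\le2\|\sigma-\sigma_0\|_1$, and so $\|\sigma\|_1\le3\|\sigma-\sigma_0\|_1$.

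As $\sigma_0$ is a median of $\sigma$, the mean of $|\sigma(v)-\sigma(v')|$ over independent uniform $v,v'\in V$ is at least $\|\sigma-\sigma_0\|_1/n$. This mean is at most twice the mean of $\operatorname{sp}(o)$. Here, when there are $d$ tables and $v,v'$ lie in the same one, we use the triangle inequality through a uniform bin of another table.
\end{proof}

We first record a consequence for fully random choices, which is essentially from~\cite{PTW}.

\begin{lemma}\label{typical}
Let $y$ start from zero, let the choices be fully random, and let $M\le n\plog$. There is a constant $K_0$ such that with probability $1-e^{-\Omega(\log^4n)}$, all $t\le M$ satisfy
\[
\sum_v|y_t(v)-t/n|\le K_0n\qquad\text{and}\qquad\max_v|y_t(v)-t/n|\le\log^4n.
\]
\end{lemma}
\begin{proof}
Let $\alpha$ be a small constant. A ball landing in $v$ increases $\Gamma$ by at most
\[
\alpha\Big(\sigma(v)-\frac1n\sum_{v'}\sigma(v')\Big)+O(\alpha^2)\Big(\cosh(\alpha u(v))+\frac\Gamma n\Big).
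\]
By \eqref{minmean} and Lemma~\ref{spread}, the conditional mean of this is at most $-\alpha(\Gamma-n)/(6dn)+O(\alpha^2)\Gamma/n$. Thus $\E_*\Gamma=O(n)$ at all times, and Markov's inequality gives the second bound.

The sum in the first bound has mean $O(n)$. By Lemma~\ref{mono}, changing one ball changes it by at most $2$. McDiarmid's inequality gives failure probability $e^{-\Omega(n^2/M)}$.
\end{proof}

Now put $w=\lceil\log^7n\rceil$, and divide the balls into \textbf{windows} of $wn$ balls.

\begin{lemma}\label{rough}
Let $x$ start from zero, let the choices be $8\lceil\log^2n\rceil$-independent, and let $t$ be any multiple of $wn$. There is a negligible $\eta$ such that for all $j\ge1$,
\[
\P\big(\max_v|x_t(v)-t/n|>jG\big)\le\eta/j^2.
\]
\end{lemma}
\begin{proof}
Let $\mathbf e_v$ be the unit vectors. For a window, define the following sums over its balls $o$:
\[
\mathcal D=\sum_o\sum_i\mathbf e_{o(i)}\mathbf e_{o(i)}^\top,\qquad\mathcal L=\sum_o\sum_{i<i'}(\mathbf e_{o(i)}-\mathbf e_{o(i')})(\mathbf e_{o(i)}-\mathbf e_{o(i')})^\top .
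\]
Note that $\E_*\mathcal D=dwI$. Let $Z$ be the block diagonal matrix with blocks $\mathcal D-\E_*\mathcal D$ and $\mathcal L-\E_*\mathcal L$, and let $\lambda=w/\log n$. The window is \emph{good} if $\|Z\|\le2\lambda$, and \emph{bad} otherwise. Lemma~\ref{freedman}, with increments $O(1)$ and variance $O(w)$, gives $\P_*(\|Z\|>\lambda)\le e^{-\Omega(\log^5n)}$.

\paragraph*{A good window.} Let $\alpha w$ be a small constant, and let $u,\sigma,\Gamma$ refer to the start of the window. For the indicator $f$ of a set $S$ of bins,
\[
f^\top\mathcal Lf=\sum_o\sum_{i<i'}|f(o(i))-f(o(i'))|.
\]
This is unchanged if $S$ is complemented, so it is within $2\lambda\min(|S|,n-|S|)$ of its mean. We integrate over the level sets of $\sigma$. The integral of $\min(|S|,n-|S|)$ is at most $\|\sigma\|_1$, so Lemma~\ref{spread} gives
\[
d^2\sum_o\operatorname{sp}(o)\ge\sum_o\sum_{i<i'}|\sigma(o(i))-\sigma(o(i'))|\ge(w/6-2\lambda)\|\sigma\|_1.
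\]
Together with \eqref{minmean} and the bound on $\mathcal D$, this yields
\[
\sum_o\min_i\sigma(o(i))\le w\sum_v\sigma(v)-\frac w{7d^3}\|\sigma\|_1.
\]
No bin is chosen more than $2dw$ times in the window. If the ball $o$ lands in $v$, we therefore have $u(v)\le\min_iu(o(i))+2dw$, and hence $\sigma(v)\le\min_i\sigma(o(i))+O(\alpha w)\cosh(\alpha u(v))$. Let $k_v\le2dw$ be the number of balls landing in $v$. By Taylor's theorem, the new potential $\Gamma'$ satisfies
\[
\Gamma'-\Gamma\le\alpha\sum_v(k_v-w)\sigma(v)+O((\alpha w)^2)\Gamma\le-\frac{\alpha w}{7d^3}(\Gamma-n)+O((\alpha w)^2)\Gamma.
\]
So $\Gamma'\le(1-2\kappa)\Gamma+n$ for a constant $\kappa\in(0,1/2)$.

\paragraph*{All windows.} Put $Y=\ln(\kappa\Gamma/n)$, which is initially negative. A good window gives $Y'\le\max(0,Y-\kappa)$. Any window gives $Y'\le Y+\alpha wn\le Y+n-\kappa$. Let $B_j$ count the bad windows among the last $j$, or among all windows if there are fewer than $j$. At time $t$ we then have
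\begin{equation}\label{lindley}
Y\le\max_{j\ge0}\,(nB_j-\kappa j).
\end{equation}
By Lemma~\ref{trace}, $B_j\le Q_1+\dots+Q_j$, where $Q_i$ has degree at most $2\lceil\log^2n\rceil$ in the choices of the $i$th last window and has negligible fourth moment. Moments of order at most four of these variables are the same as with fully random choices, where the $Q_i$ are independent. The fourth central moment of their sum is thus $j^2$ times a negligible quantity. Hence $\P(B_j>\kappa j/(2n))\le\eta'/j^2$ with $\eta'$ negligible.

Let $j_0$ be a power of two, and take a union bound over the powers of two $j\ge j_0$. Except with probability $2\eta'/j_0^2$, inequality \eqref{lindley} gives $Y\le j_0$. In that case $\max_v|u(v)|=O(w(\log n+j_0))$, which is at most $j_0G$. The lemma follows.
\end{proof}

\section{Bounding the probability of a bad round}\label{roundapp}
For slots $a'<a<a'+n$, let $p_t(a,a')$ be the fraction of tuples $o\in\Omega$ for which ball $t$ would compare $a$ with $a'$ if $\omega_t=o$. Whether a given $o$ does so is determined by the loads of its bins in $y^a$, $y^{a-1}$, $y^{a'}$ and $y^{a'-1}$. Hence $p_t(a,a')$ is a local statistic. So are the indicators that ball $t$ compares $a$ with $a'$, and that it touches a given slot.

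\begin{lemma}\label{align}
Fix $a'<a<a'+n$ and one of the first $\plog$ pieces. With fully random choices, the sum of $p_t(a,a')$ over the piece is $\Omega(\Delta/(n\log^5n))$ with probability at least $1-e^{-\log^3n}$.
\end{lemma}
\begin{proof}
By periodicity we may assume $0<a'<a\le2n$. All processes $y^c$ involved then satisfy $y\le y^c\le y+2$. Call a time \emph{typical} if the two bounds of Lemma~\ref{typical} hold.

Let $K=10d^2K_0$, and call a bin $v$ \emph{central} at time $t$ if $|y_t(v)-t/n|\le K$. At a typical time, at most $n/(10d^2)$ bins are not central. So any $d-1$ given choices of the next ball are all central with probability at least $0.9$.

Divide the piece into \emph{epochs} of $n\lceil\log^5n\rceil$ balls. An epoch \emph{succeeds} if it contains $n$ steps with $p_t(a,a')\ge1/(2n^2)$, or if an atypical time has occurred by its end. We show that, given any past, an epoch succeeds with probability $\Omega(1)$. The lemma then follows from Azuma's inequality and Lemma~\ref{typical}. Since an atypical time counts as a success, all estimates below are needed only at typical times.

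\paragraph*{Reaching the centre.} A ball changes slot $a$ only if $y^{a-1}$ puts it in $\pi(a)$. If $y^a$ does the same, the slot stays in its bin and rises by one. Otherwise the slot moves to the bin chosen by $y^a$ and rises by zero or one. The same holds for $a'$.

Let $h$ be the height of a slot minus $t/n$. The slot is \emph{low} if $h\le-K-1$, and \emph{high} if $h\ge K+4$. The bin of a low slot is not central. A ball that chooses this bin and otherwise only central bins raises the slot without moving it; we call such a ball a \emph{push}. A push has probability at least $0.9d/n\ge1.8/n$. A high slot can rise only if the ball chooses its bin and no central bin, which has probability at most $0.1/n$.

Meanwhile $t/n$ grows by $1/n$ per step. For a small constant $\alpha$, the sum $W$ of $e^{\alpha|h|}$ over our two slots therefore has conditional mean at most $(1-\Omega(1/n))W+O(1/n)$ after one step. At the start of the epoch, $W\le e^{O(\log^4n)}$. By Markov's inequality, with probability at least $1/2$, after half of the epoch either an atypical time has occurred or both slots have $|h|=O(1)$.

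\paragraph*{Aligning the slots.} Each ball touches one of the two slots with probability at most $2d/n$. We repeatedly use the following consequence. Suppose that a certain kind of touching ball has conditional probability $\Omega(1/n)$ at each step. Then with probability $\Omega(1)$, the next $\Theta(n)$ steps contain a prescribed bounded number of such balls and no other ball touching the two slots. So each of the following phases can be completed in $O(n)$ steps with probability $\Omega(1)$.
\begin{enumerate}
\item Wait, with neither slot touched, until both are low.
\item If there are $d$ tables and both slots lie in the same table $i$, move slot $a$ to another table as described below. Then wait again until both are low.
\item Push the lower slot until the heights agree. Pushes do not touch the other slot, whose bin is not central.
\item Wait for $n$ steps with neither slot touched.
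\end{enumerate}
During phase 4, any ball that chooses the two bins and otherwise only central bins compares $a$ with $a'$. Thus $p_t(a,a')\ge0.9/n^2$, and the epoch succeeds.

It remains to describe phase 2. Order the choices of a ball lexicographically by the pair (load in $y^a$, table), and consider the least pair among the choices outside table $i$. With probability at least $0.9$ these choices are all central. So some pair $(\mu,j)$, with $\mu=t/n+O(1)$ and $\mu>H(a)$, is the least pair with probability $\Omega(1)$. Each ball changes only one load. This probability therefore stays $\Omega(1)$ during the next $\varepsilon n$ steps, for a small constant $\varepsilon$.

Consider the balls that choose $\pi(a)$ and have this least pair. They do not touch $a'$, which lies in another bin of table $i$. As long as $(H(a),i)<(\mu,j)$, each of them raises slot $a$ without moving it. After $O(1)$ of them we have $(H(a)-1,i)<(\mu,j)<(H(a),i)$. The next one moves the slot to table $j\ne i$, at height $t/n+O(1)$.
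\end{proof}

\begin{proof}[Proof of Lemma~\ref{goodround}]
There are only $n^{O(1)}$ rounds, pieces, blocks and pairs of slots, so we may fix one of each.

\paragraph*{Condition G1.} Put $L_0=\lfloor L/d\rfloor$. A component violating G1 has at least $L_0$ links. Hence there are distinct times $t_1,\dots,t_{L_0}$ in the round and subsets $S_1,\dots,S_{L_0}$ of the block with the following properties: $2\le|S_i|\le d$, each $S_i$ with $i>1$ meets an earlier one, and ball $t_i$ touches all slots of $S_i$.

With fully random choices, a given such sequence occurs with probability at most $\prod_i(d/n)^{|S_i|}$. We sum over the sequences. The pair $(t_1,S_1)$ contributes a factor $n^{O(1)}$, and each later pair contributes a factor of at most
\[
4L\Delta n\cdot L\sum_{j=2}^db^{j-1}(d/n)^j=O(L^2\Delta b/n)\le1/2.
\]
The expected number of sequences that occur is thus negligible. This number is a sum of $n^{O(L)}$ products of at most $L$ local statistics. By Corollary~\ref{local}, its expectation is negligible under $\E$ too.

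\paragraph*{Condition G2.} Consider two matrices with rows indexed by segment $j$ and columns by segment $j-1$. Let $A_{a,a'}$ count the balls of the piece that compare $a$ with $a'$, and let $\bar A_{a,a'}=\sum_tp_t(a,a')$, summed over the piece.

We first bound $\bar A$ from below. Each entry lies in $[0,\Lambda]$, where $\Lambda=d^2\Delta/n$. By Lemma~\ref{align}, there is a $\rho=\Theta(\log^{-5}n)$ with $\P_*(\bar A_{a,a'}<\rho\Lambda)\le e^{-\log^3n}$. For $q=\lceil\log^7n\rceil$, Corollary~\ref{local} gives
\[
\E(1-\bar A_{a,a'}/\Lambda)^q\le(1-\rho)^q+2e^{-\log^3n}.
\]
By Markov's inequality, $\P(\bar A_{a,a'}\le\rho\Lambda/2)\le e^{-\rho q/2}+2e^{\rho q-\log^3n}$. This is negligible, since $\rho q=\Theta(\log^2n)$.

Next we bound $A-\bar A$. With fully random choices it is a martingale. The contribution of one ball to $A$ has norm at most $d$ and is supported on the slots that the ball touches. Each slot is touched with probability at most $d/n$. So Lemma~\ref{freedman} applies with increments $O(1)$ and variance $O(\Delta)$, both to $A-\bar A$ and to each of its row sums.

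Put $\lambda=\sqrt\Delta\log^3n$. Each of these quantities exceeds $\lambda$ in norm with $\P_*$-probability $e^{-\Omega(\log^6n)}$. By Lemma~\ref{trace} and Corollary~\ref{local}, each exceeds $2\lambda$ with negligible $\P$-probability.

Assume that all these bounds hold, and let $S,S'$ be as in G2. Write the indicator of $S'$ as the all-ones vector minus the indicator of its complement. Then
\begin{align*}
\sum_{a\in S,\,a'\in S'}A_{a,a'}&\ge\frac{\rho\Lambda}2|S||S'|-2\lambda|S|-2\lambda\sqrt{|S|(s-|S'|)}\\
&\ge|S|\Big(\frac{\rho\Lambda\theta s}2-\frac{4\lambda}{\sqrt\theta}\Big)\ge\frac{d^2|S|}\theta .
\end{align*}
The last step uses $\rho\Lambda\theta s=\Omega(\log^{50}n)$, $\lambda/\sqrt\theta=O(\log^{45}n)$ and $1/\theta=O(\log^{14}n)$. One ball compares at most $d^2$ of these pairs, so G2 holds.
\end{proof}

\section{Completing the proofs}\label{finishapp}
We now prove Theorems~\ref{mainthm} and~\ref{leftthm}. Let $x$ be the true process. Let $g$ be the bound on the gap from Theorem~\ref{berthm} for the scheme in question, with $\gamma+2$ in place of $\gamma$.

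Let $t$ be the largest multiple of $wn$ that is at most $m-M_0$, or let $t=0$ if $m<M_0$. Put $M=m-t$, so that $M\le n\plog$. Let $y$ be the process that starts from zero and receives only the last $M$ balls. Their choices are as independent as those of the whole sequence.

By Lemma~\ref{rough}, except with negligible probability, the vector $x_t-t/n$ is one of the starts covered by Theorem~\ref{forget}. It may depend on the last $M$ balls, but the theorem holds for all starts simultaneously. By that theorem and Lemma~\ref{mono}, except with negligible probability,
\[
x_m\le t/n+y_M+1.
\]
If $m<M_0$ this holds trivially, as then $x=y$.

For each bin $v$, the load $y_M(v)$ is an observable. Theorems~\ref{transfer} and~\ref{berthm} give
\[
\P\big(y_M(v)>M/n+g\big)\le n^{-\gamma-2}+n^{-\omega(1)}.
\]
By a union bound, the maximum load is at most $m/n+g+1$ with probability $1-n^{-\gamma}$.

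For the expectation, take $\gamma=2$ and let $F=\max_v|x_t(v)-t/n|$. The gap is always at most $F+M$. Its expectation is therefore at most
\[
g+1+(G+M)n^{-2}+\E(F-G)_+ ,
\]
and the last term is negligible by Lemma~\ref{rough}. This completes both proofs. \qed

\section{Open problems}\label{openapp}
\textbf{Simple tabulation:} Does simple tabulation give a gap of $O(\log\log n)$ for all $m$, as asked in~\cite{AKT}? Our proof does not show this, since the checks in Theorem~\ref{circuit} involve dependent sets of keys. Step (2) does carry over, and it gives the following weaker bound.

\begin{theorem}\label{tabthm}
Let $h_1,\dots,h_d$ be independent simple tabulation hash functions with $c=O(1)$ characters, and let $m=n^{O(1)}$. In either scheme the maximum load is $m/n+O(\log^8n)$ whp.
\end{theorem}
\begin{proof}
We use two facts from~\cite{Pat}. First, for any $W$ keys, the position characters can be ordered so that each is the last one of at most $W^{1-1/c}$ keys. Second, if at most $n^{1-\Omega(1)}$ keys are hashed into $\Theta(n)$ bins, then whp every bin gets $O(1)$ of them.

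Consider a window, possibly the incomplete final one, and group its keys by their last position character. Reveal the table entries of all $d$ functions in this order. Each group contributes a positive semidefinite matrix $X$ to the block diagonal matrix formed from $\mathcal D$ and $\mathcal L$ in Lemma~\ref{rough}. Given the earlier entries, each key of the group is uniform on $\Omega$, so $Z$ is a martingale.

The collisions within a group under each $h_i$ are determined by the earlier entries. We may therefore discard the groups in which some $h_i$ sends more than a suitable constant number of keys to one bin, and whp there are none. For the remaining groups $\|X\|=O(1)$, so $X^2\preceq O(1)X$ and the total variance is $O(w)$. By Lemma~\ref{freedman}, whp $\|Z\|\le2w/\log n$ for all windows.

Now \eqref{lindley} gives $Y\le0$ after the last complete window, so the gap at that time is $O(w\log n)$. The final window adds $O(w)$ balls to any bin.
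\end{proof}

\textbf{The amount of independence:} Witness trees need only $O(\log n)$-independence when $m=O(n)$. Is that enough for every $m$, or does the heavily loaded case need more?

\textbf{Other tie-breaking rules:} Lemma~\ref{mono} uses that all processes break ties in the same way. What happens if ties are broken by an adversary who knows the hash functions?

\end{document}
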